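\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}
\def\cR{\mathcal R}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\begin{document}
\title{A Chern--Lashof inequality for the M\"obius energy of submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{120mm}
{\bf Abstract:} Let $M$ be a closed connected oriented $m$-dimensional
submanifold of $\R^n$. Its M\"obius energy, in the sense of Kusner and
Sullivan, is
$$
E(M)=\int_M\int_M\frac{(1-\cos\theta)^m}{|x-y|^{2m}}\,dx\,dy,
$$
where $\theta$ is the conformal angle. Freedman, He and Wang showed that
for curves in $\R^3$ this energy bounds the knot type. We obtain the
corresponding results in every dimension and codimension. For surfaces of
genus $g$, an integral identity gives $E\geq 4\pi^2g$. In general, the sum
of the intermediate Betti numbers is at most $C(n)E$, and the number of
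isotopy types grows at most exponentially with the energy.
\end{minipage}
\end{center}

\section*{1. Introduction}

Let $M$ be a smooth, closed, connected, oriented $m$-dimensional
submanifold embedded in $\R^n$, $1\leq m<n$. For $x\neq y$ in $M$ let
$\cR_{xy}$ be the linear reflection in the hyperplane $(x-y)^\perp$. With
positive orthonormal bases $\{e_i\}$ of $T_xM$ and $\{f_j\}$ of $T_yM$, put
$$
a_{ij}=\langle \cR_{xy}e_i,f_j\rangle,\qquad \cos\theta=-\det(a_{ij}).
\eqno(1.1)
$$
We write $\cos\theta_1,\dots,\cos\theta_m$ for the singular values of
$(a_{ij})$. The {\it M\"obius energy} of Kusner and Sullivan [12] is
$$
E(M)=\int_M\int_M\frac{(1-\cos\theta)^m}{|x-y|^{2m}}\,dx\,dy.
\eqno(1.2)
$$
It is finite, it is invariant under M\"obius transformations, and it
vanishes on round spheres. For $m=1$ it is O'Hara's knot energy [14], by
the cosine formula of Doyle and Schramm.

Our first result is an integral identity for surfaces. We give a surface
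its induced complex structure, write $z,w$ for complex coordinates of the
points $x,y$, and set $G=\log|x-y|^2$.

\medskip
{\bf Theorem 1.1} {\it Let $M\subset\R^n$ be a closed connected oriented
surface of genus $g$, and let $\phi_1dz,\dots,\phi_gdz$ be a basis of
holomorphic one-forms with $\int_M\phi_k\bar\phi_l\,dA_z=\delta_{kl}$. Then
$$
\begin{aligned}
E(M)=4\pi^2g&+4\int_M\int_M\Big|G_{z\bar w}
-\pi\sum_k\phi_k(z)\overline{\phi_k(w)}\Big|^2dA_z\,dA_w\\
&+\int_M\int_M\frac{\sin^2\theta_1\sin^2\theta_2}{|x-y|^4}\,dx\,dy,
\end{aligned}
\eqno(1.3)
$$
where $dA_z,dA_w$ are the coordinate area elements. In particular,}
$$
E(M)\geq 4\pi^2g.
\eqno(1.4)
$$

The following example shows that the constant cannot be raised by more than
the factor $5\pi/12<1.31$.

\medskip
{\bf Example 1.} On the Clifford torus $(e^{is},e^{it})/\sqrt2$ we have
$|x-y|^2=a+b$, where $a=1-\cos(s-s')$ and $b=1-\cos(t-t')$. Hence
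$G_{z\bar w}=\frac12ab/(a+b)^2$. The mean value of $a/(a+\lambda b)$ is
$J(\lambda)=\frac2\pi\arctan\lambda^{-1/2}$, so the mean value of
$a^2b^2/(a+b)^4$ is $\frac12J''(1)+\frac16J'''(1)=\frac5{48\pi}$. For a
surface in $S^3$ we have $\sin\theta_1\sin\theta_2=0$. Formula $(3.2)$
below therefore gives
$$
E=\frac{5\pi^3}{3}.
\eqno(1.5)
$$

For curves, the basic theorem relating the energy to topology is the
following.

\medskip
{\bf Theorem 1.2} (Freedman--He--Wang [9]) {\it A knot in $\R^3$ with
crossing number $c$ has $E\geq2\pi c$. Consequently a curve of small energy
is unknotted, and the number of knot types with $E\leq\Theta$ is at most
exponential in $\Theta$.}

\medskip
The energies of Kusner--Sullivan [12] and Auckly--Sadun [2] were introduced
in order to carry this theory to higher dimensions. The problem they raise
is whether $(1.2)$ still controls topology and knotting when $m\geq2$. We
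prove that it does, with the same rates. Below, $h$ is the second
fundamental form, and isotopic means smoothly ambient isotopic.

\medskip
{\bf Theorem 1.3} {\it There are positive constants $\varepsilon_0$ and
$C$, depending only on $n$, with the following properties. Let
$M\subset\R^n$ be a closed connected oriented $m$-dimensional submanifold.

{\rm (i)} If $E(M)<\varepsilon_0$, then $M$ is isotopic to a round sphere.
Otherwise $M$ is isotopic to a submanifold $X$ with
$$
\int_X|h|^m\leq C\,E(M).
\eqno(1.6)
$$

{\rm (ii)} The Betti numbers of $M$, over any field, satisfy
$$
\sum_{i=1}^{m-1}b_i(M)\leq C\,E(M).
\eqno(1.7)
$$

{\rm (iii)} The submanifolds with $E\leq\Theta$ fall into at most
$e^{C\Theta}$ isotopy types.}

\medskip
{\it Remark 1.1.} No bound on curvature, volume or diameter is assumed. The
linear growth in $(1.7)$ is optimal (see Section 6). The constants in
Theorem 1.3 come from a compactness argument and are not explicit.

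\medskip
{\it Remark 1.2.} O'Hara [15] proved that $E$ is self-repulsive among
submanifolds of uniformly bounded geometry. K\"afer and von der Mosel [10]
proved that admissible sets of finite energy are Reifenberg flat, and indeed
Lipschitz submanifolds, at scales which depend on the set. Kolasi\'nski,
Strzelecki and von der Mosel [11] obtained a doubly exponential bound on the
number of isotopy types for Menger and tangent-point energies. Their
theorem needs a diameter bound and an exponent above the scale-invariant
one. A different M\"obius invariant energy for two-spheres was studied by
Demichelis [7].

\medskip
{\it Remark 1.3.} The proof of Theorem 1.1 adapts the reproducing kernel
argument of Bergman and Schiffer [3]. Our kernel is a relative of the
infinitesimal cross ratio of Langevin and O'Hara [13]. For Theorem 1.3 we
use Reifenberg's flatness [16], point selection as in Choi--Schoen [6], and
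a decomposition along necks in the spirit of Anderson--Cheeger [1].

\section*{2. Preliminaries}

We write $T_x$ both for $T_xM$ and for the orthogonal projection onto it.
As in [10], we use the unoriented angle
$$
\omega(x,y)=\|\cR_{xy}T_x\cR_{xy}-T_y\|=\max_i\sin\theta_i.
$$
It vanishes exactly when some round $m$-sphere or $m$-plane is tangent to
$T_x$ at $x$ and to $T_y$ at $y$. This condition is M\"obius invariant.
Define a measure on $M\times M$ and its total mass by
$$
d\mu=\frac{\omega^{2m}}{|x-y|^{2m}}\,dx\,dy,\qquad F(M)=\mu(M\times M).
$$
Since $|\cos\theta|\leq\sqrt{1-\omega^2}\leq1-\omega^2/2$, we have
$$
F(M)\leq2^mE(M).
\eqno(2.1)
$$
We shall prove Theorem 1.3 with $F$ in place of $E$, and orientability will
not be used. The inversion $\iota_w(z)=(z-w)/|z-w|^2$ satisfies
$$
D\iota_w(z)=|z-w|^{-2}\cR_{wz}.
\eqno(2.2)
$$

For closed sets $S,S'$ let
$$
D_{x,r}(S,S')=\frac1r\max\Big\{\sup_{S\cap B(x,r)}\dist(\cdot,S'),\
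\sup_{S'\cap B(x,r)}\dist(\cdot,S)\Big\}.
$$
For $x\in S$ let $\beta_S(x,r)$ be the minimum of $D_{x,r}(S,P)$ over the
$m$-planes $P$ through $x$. The orthogonal projection onto $P$ is $\pi_P$.

Let $d$ be a positive $1$-Lipschitz function on $\R^n$. If
$\kappa=\kappa(n)\leq1/100$ is small enough, a Whitney partition of unity
gives a smooth function $\sigma$ with
$$
\frac{\kappa d}{40}\leq\sigma\leq\frac{\kappa d}{20},\qquad
|D^i\sigma|\leq\frac1{10}\sigma^{1-i}\quad(i=1,2,3).
\eqno(2.3)
$$
We fix $\kappa$, and one such $\sigma$ for each $d$. We call $S$
{\it $\eta$-flat at $d$} if $\beta_S(x,\kappa d(x))\leq\eta$ for all
$x\in S$. Two sets are {\it $\eta$-close at $d$} if each point $x$ of
either set lies within $\eta d(x)$ of the other.

Finally we fix $\delta=\delta(n)<\kappa/2$, small compared with the
constant $\eta_0$ of Lemma 4.6. That lemma does not involve $\delta$. The
constants implied by $O(\delta)$ depend on $n$ but not on $\delta$; other
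constants may depend on both. The {\it flatness radius} of $M$ is
$$
\varrho(x)=\sup\{r:\ \beta_M(x,s)\leq\delta\ \hbox{ for all }s\leq r\}.
\eqno(2.4)
$$
It is finite and has a positive lower bound, since $M$ is compact and
smooth.

\section*{3. Proof of Theorem 1.1}

For $u\in T_x$ and $v\in T_y$, differentiation gives
$$
d_xd_yG(u,v)=-\frac{2\langle \cR_{xy}u,v\rangle}{|x-y|^2}.
\eqno(3.1)
$$
The measure $|G_{z\bar w}|^2dA_zdA_w$ does not depend on the coordinates.
Choose them so that $\partial_z=\frac12(e_1-ie_2)$ at $x$ and
$\partial_w=\frac12(f_1-if_2)$ at $y$. Then, with $a=(a_{ij})$,
$$
G_{z\bar w}=-\frac{a_{11}+a_{22}+i(a_{12}-a_{21})}{2|x-y|^2},\qquad
4|G_{z\bar w}|^2=\frac{|a|^2+2\det a}{|x-y|^4}.
$$
Moreover
$$
(1+\det a)^2-|a|^2-2\det a=\det(I-a^ta)=\sin^2\theta_1\sin^2\theta_2.
$$
By $(1.1)$ it follows that
$$
E(M)=4\int_M\int_M|G_{z\bar w}|^2dA_zdA_w
+\int_M\int_M\frac{\sin^2\theta_1\sin^2\theta_2}{|x-y|^4}\,dx\,dy.
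\eqno(3.2)
$$
The same computation shows that $G_{z\bar w}$ is locally bounded, because
$1-\cos\theta=O(|x-y|^2)$.

Now fix $x$, and use one coordinate for both points near $x$. If the metric
is $\lambda|dz|^2$, Taylor's formula gives
$$
|x-y|^2=\lambda|z-w|^2+O(|z-w|^3),\qquad
\partial_z|x-y|^2=\lambda\,\overline{(z-w)}+O(|z-w|^2).
$$
Thus $G_z$ is a smooth function of $y\in M\setminus\{x\}$, and
$G_z=(z-w)^{-1}+O(1)$ near $x$. Let $\phi\,dw$ be holomorphic. Then
$d(G_z\phi\,dw)=2i\,G_{z\bar w}\phi\,dA_w$, so by Stokes' theorem
$$
\int_MG_{z\bar w}\,\phi(w)\,dA_w
=-\frac1{2i}\lim_{r\to0}\oint_{|w-z|=r}G_z\,\phi\,dw=\pi\phi(z).
\eqno(3.3)
$$
Hence $\pi\sum_k\phi_k(z)\bar\phi_k$ is the orthogonal projection of
$G_{z\bar w}$ onto the span of $\bar\phi_1,\dots,\bar\phi_g$, and
$$
\int_M|G_{z\bar w}|^2dA_w=\pi^2\sum_k|\phi_k(z)|^2
+\int_M\Big|G_{z\bar w}-\pi\sum_k\phi_k(z)\overline{\phi_k(w)}\Big|^2dA_w.
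$$
Integrating in $z$ and substituting into $(3.2)$, we obtain $(1.3)$. This
proves Theorem 1.1.

\section*{4. The Lemmas}

We write $\alpha_m$ for the volume of the unit $m$-ball.

\medskip
{\bf Lemma 4.1} {\it Let $x\in M$ and $r<\varrho(x)$, and let $P$ be an
$m$-plane through $x$ with $D_{x,r}(M,P)\leq\delta$. Let $\Gamma$ be the
$(n-m-1)$-sphere of radius $r/2$ about $x$ in the plane normal to $P$.

{\rm (a)} We have $\dist(\Gamma,M)\geq r/4$, and $\Gamma$ links $M$
modulo $2$.

{\rm (b)} If $g:M\cap B(x,r)\to\R^n$ is smooth and $|g(z)-z|\leq r/4$ for
all $z$, then the image of $g$ has $m$-dimensional measure at least
$\alpha_m(r/2)^m$.}

\medskip
{\it Proof.} The distance bound is immediate. For small $r$ the disc bounded
by $\Gamma$ meets $M$ once and transversally. Let $r'\in[r/2,r]$ have
corresponding data $P',\Gamma'$. The sine of the angle between $P$ and $P'$
is at most $6\delta$. So $\Gamma'$ can be rotated and dilated to $\Gamma$
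inside $B(x,r)$, at distance at least $r/5$ from $P$, hence without meeting
$M$. This proves (a).

The translates of $\Gamma$ along $P$ by less than $r/2$ also miss $M$. Thus
$\pi_P:M\cap B(x,r)\to P$ has degree one modulo $2$ over $P\cap B(x,r/2)$.
The linear homotopy from $\pi_P$ to $\pi_P\circ g$ is proper over this
disc. So $\pi_P\circ g$ covers the disc, which gives (b).

\medskip
The next lemma assumes no upper bound on volume.

\medskip
{\bf Lemma 4.2} {\it Let $M_j$ be closed connected $m$-dimensional
submanifolds with $0\in M_j$ and $\diam M_j\geq1$. Suppose that for some
$L_j\to\infty$ and $c\in(0,1)$:

{\rm (a)} $\mu_j\{(x,y)\in B(0,L_j)^2:\ |x-y|>1/L_j\}\to0$;

{\rm (b)} for all $x\in M_j\cap B(0,L_j)$ and $s\in[1/L_j,1]$ there is
$y\in M_j\cap B(x,s)$ with $\varrho_j(y)>cs$.

\noindent
Then a subsequence converges, locally in Hausdorff distance, to an
$m$-plane or a round $m$-sphere. If $\diam M_j\to\infty$, the limit is a
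plane.}

\medskip
{\it Proof.} Pass to a subsequence converging to a closed set $S$. By
connectedness $S$ is infinite, and it is unbounded if $\diam M_j\to\infty$.

Let $V_j$ be the image of the volume measure of $M_j$ under
$x\mapsto(x,T_xM_j)$. We may assume that $V_j(U)$ converges in $[0,\infty]$
for all $U$ in a countable base of open sets. Let $\hat S$ consist of the
pairs $(x,T)$ all of whose basic neighbourhoods have positive limit.

By (b) and Lemma 4.1, the volume of $M_j$ in any ball centred on $S$ has
positive lower limit. As the Grassmannian is compact, every $x\in S$ occurs
in some pair of $\hat S$. By (a), two such pairs $(x,T)$ and $(y,T')$ with
$x\neq y$ satisfy $\cR_{xy}(T)=T'$. So $\hat S$ is the graph of a plane
field $T_x$ on $S$ with $\omega\equiv0$.

Invert at $0$. By $(2.2)$ all these planes become parallel to $T_0$. The
condition $\omega=0$ now says that the difference of any two points of
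$\iota_0(S\setminus\{0\})$ lies in $T_0\cup T_0^\perp$. A nonzero vector in
$T_0$ and a nonzero vector in $T_0^\perp$ have their difference in neither
space. Hence the inverted set lies in one translate of $T_0$ or in one
translate of $T_0^\perp$. This leaves two cases.

\medskip
{\bf Case 1.} {\it $S$ lies in an $m$-sphere or $m$-plane $\Sigma$.}
Suppose $S\neq\Sigma$. Then $S\cup\{\infty\}$ is a proper compact subset of
an $m$-sphere, possibly with an isolated point added. Alexander duality
gives $\tilde H_{n-m-1}(\R^n\setminus S;\mathbb Z_2)=0$.

By (b) and Lemma 4.1 there are spheres $\Gamma_j$ of radius $c/2$ which
link $M_j$ and subconverge to a sphere $\Gamma$ disjoint from $S$. Now
$\Gamma$ bounds a compact chain in $\R^n\setminus S$. For large $j$ this
chain misses $M_j$, and $\Gamma_j$ is homotopic to $\Gamma$ in the
complement of $M_j$. This is a contradiction, so $S=\Sigma$.

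\medskip
{\bf Case 2.} {\it $S$ lies in an $(n-m)$-sphere or $(n-m)$-plane
$\Sigma$, and $T_x=(T_x\Sigma)^\perp$ on $S$.} We show that this cannot
happen. Apply (b) near two points of $S$, with $s$ small. We obtain $r>0$
and points $y_j^i\to y^i\in S$, $i=1,2$, with $\varrho_j(y^i_j)>r$ and
$|y^1-y^2|>3r$. Put $A_j^i=M_j\cap B(y_j^i,r)$. Along a subsequence we may
assume that the volumes satisfy $|A_j^1|\geq|A_j^2|$.

By (a) and averaging, there are $w_j\in A_j^1$ with
$$
|A_j^2|\int_{A_j^2}\omega(w_j,z)^{2m}dz\to0.
\eqno(4.1)
$$
Assume $(w_j,T_{w_j}M_j)\to(w,T)$. Since $|A_j^2|$ is bounded below and
$(y^2,T_{y^2})\in\hat S$, $(4.1)$ forces $T=\cR_{wy^2}(T_{y^2})=T_w$.

The inversion $\iota_w$ maps $\Sigma\setminus\{w\}$ into $b+T_w^\perp$ for
some $b\in T_w$. Let $N_j$ be the projection onto $(T_{w_j}M_j)^\perp$, and
define
$$
g_j(z)=\iota_w^{-1}\big(b+N_j\,\iota_{w_j}(z)\big),\qquad z\in A_j^2.
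$$
Since $A^2_j$ approaches $\Sigma$, we have $g_j(z)-z\to0$ uniformly. By
$(2.2)$, the differential of $g_j$ on $T_zM_j$ has norm at most a constant
times $\omega(w_j,z)$. The area formula, the Cauchy--Schwarz inequality and
$(4.1)$ show that the measure of $g_j(A_j^2)$ tends to $0$. This
contradicts Lemma 4.1(b).

\medskip
{\bf Lemma 4.3} {\it There is $\varepsilon\in(0,1)$ such that, if $x\in M$,
$R\leq\diam M$ and $\mu(B(x,R)^2)<\varepsilon$, then
$\varrho(x)>\varepsilon R$.}

\medskip
{\it Proof.} Otherwise there are $M_j,x_j,R_j$ with
$\mu_j(B(x_j,R_j)^2)\to0$ and $R_j/\varrho_j(x_j)\to\infty$. Choose
$y_j\in M_j$ at which $(R_j-|y-x_j|)/\varrho_j(y)$ is at least half its
supremum, and put $l_j=R_j-|y_j-x_j|$. Then $l_j/\varrho_j(y_j)\to\infty$,
and $\varrho_j\geq\varrho_j(y_j)/4$ on $M_j\cap B(y_j,l_j/2)$.

Normalize so that $y_j=0$ and $\varrho_j(0)=1$. By Lemma 4.2 a subsequence
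converges to a plane. Then $\beta_{M_j}(0,s)\to0$ uniformly for
$s\in[1/2,2]$. So $\varrho_j(0)\geq2$ for large $j$, a contradiction.

\medskip
We need a counting fact familiar from computational geometry (cf.\ [4]).

\medskip
{\bf Lemma 4.4} {\it Let $Y\subset\R^n$ be finite and $L\geq1$. Consider
the dyadic cubes $Q$, of any side $\ell$, such that two points of $Y$ lie
within $L\ell$ of $Q$ and are at least $\ell/L$ apart. There are at most
$C(n,L)|Y|$ such cubes.}

\medskip
{\it Proof.} Order $Y$ so that each $y_k$ maximizes the distance $t_k$ to
$\{y_1,\dots,y_{k-1}\}$, with $t_1=\infty$. For any $t>0$, every point of
$Y$ is at distance less than $t$ from $\{y_k:t_k\geq t\}$. Take
$t=\ell/(3L)$. We find two distinct points of this set within $(L+1)\ell$
of $Q$. The later one, say $y_k$, has
$$
\ell/(3L)\leq t_k\leq(2L+2+\sqrt n)\ell.
$$
Each $k$ arises in this way from at most $C(n,L)$ cubes.

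\medskip
Call $(x,r)$ {\it bad} if $x\in M$, $r\leq\diam M$ and
$\beta_M(x,r)>\delta$. A pair $(z,t)$ is a {\it witness} for $(x,r)$ if
$|x-z|\leq t$ and $r\leq t<2r$.

\medskip
{\bf Lemma 4.5} {\it Let $\diam M=1$. There is a set
$Z\subset M\times(0,1]$ with $|Z|\leq C(1+F(M))$ which contains a pair
$(z_0,1)$ and a witness for every bad pair.}

\medskip
{\it Proof.} Call a ball $B=B(x,R)$ with $x\in M$ and $R\leq1$ heavy if
$\mu(B^2)\geq\varepsilon$. The radii of heavy balls have a positive lower
bound. Choose disjoint heavy balls successively, each with radius at most
twice the infimum of the radii still available. The process stops, and the
set $Y$ of centres has $|Y|\leq F(M)/\varepsilon$. A heavy ball $B(x,R)$
meets a chosen ball of radius at most $2R$, so $\dist(x,Y)<3R$. Hence
Lemma 4.3 gives
$$
\varrho(x)>\frac\varepsilon3\min\{\dist(x,Y),1\}.
\eqno(4.2)
$$

We claim that for some $L=L(n)$ every bad pair satisfies one of
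$$
\begin{gathered}
r>1/L,\qquad \diam(Y\cap B(x,Lr))\geq r/L,\\
\mu\{(y,z)\in B(x,Lr)^2:\ |y-z|>r/L\}\geq1/L.
\end{gathered}
\eqno(4.3)
$$
If not, take counterexamples with $L\to\infty$, normalized by $x=0$ and
$r=1$. Let $x'\in M\cap B(0,\sqrt L)$ and $L^{-1/2}\leq s\leq1$. By
connectedness there is $x''\in M$ with $|x'-x''|=s/2$. One of $x',x''$ is
at least $s/8$ from $Y$, because the second alternative fails. By $(4.2)$
its flatness radius exceeds $\varepsilon s/24$. So Lemma 4.2 applies with
$L_j=\sqrt L$, and a subsequence converges to a plane. This contradicts
$\beta_M(0,1)>\delta$.

For a bad pair let $t$ be the power of $2$ with $r\leq t<2r$, and take a
dyadic cube of side $2^{-n}t$ containing $x$. The first alternative in
$(4.3)$ yields at most $C$ cubes. The second yields at most $C|Y|$, by
Lemma 4.4. The third yields at most $CF(M)$, since a given pair $(y,z)$
contributes to boundedly many cubes. For each cube choose one pair $(z,t)$
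with $z\in M$ in the cube, and add a pair $(z_0,1)$. This is the set $Z$.

\medskip
We next smooth a flat set. The defining equation below is of the type used
by Fefferman, Mitter and Narayanan [8].

\medskip
{\bf Lemma 4.6} {\it There is $\eta_0=\eta_0(n)>0$ such that each set $S$
which is $\eta_0$-flat at $d$ determines a smooth properly embedded
$m$-dimensional submanifold $N(S,d)$ with these properties.

{\rm (a)} For fixed $d$, the germ of $N(S,d)$ at $z$ depends only on
$S\cap B(z,\kappa d(z))$. It equals the germ of $S$ if $S$ is empty, or is
a plane, in this ball.

{\rm (b)} The integral of $|h|^m$ over $N(S,d)\cap B(z,\kappa d(z))$ is at
most $C$.

{\rm (c)} Let $S,S'$ be compact, $\eta_0$-flat at $d,d'$ respectively, and
$\eta_0$-close at $d$. Let $d/4\leq d'\leq4d$ on $S$. Then $N(S,d)$ and
$N(S',d')$ are isotopic. The intermediate submanifolds are given by a local
formula. They are stationary near $z$ if $S$ and $S'$ agree with the same
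plane in $B(z,5\kappa d(z))$.

{\rm (d)} If $S$ is a smooth closed submanifold and $d$ is a sufficiently
small constant, then $N(S,d)$ is isotopic to $S$.}

\medskip
{\it Proof.} Let $p(w)$ be the nearest point of $S$ to $w$, which is unique
for almost every $w$. Let $\psi$ be a radial mollifier supported in the
unit ball. On $U=\{z:\dist(z,S)<\sigma(z)\}$ define
$$
\pi(z)=\int\sigma(z)^{-n}\psi\Big(\frac{w-z}{\sigma(z)}\Big)p(w)\,dw.
$$
Let $x\in S$ and $s=\sigma(x)$, and let $P$ realize
$\beta_S(x,\kappa d(x))$. For $w\in B(x,4s)$ we have
$$
\dist(p(w),P)\leq40\eta_0s,\qquad |w-p(w)|\leq\dist(w,P)+40\eta_0s.
$$
By Pythagoras' theorem, $|p(w)-\pi_P(w)|\leq C\sqrt{\eta_0}\,s$. The kernel
reproduces affine maps. Differentiating it and using $(2.3)$, we get
$$
|D^i(\pi-\pi_P)|\leq C\sqrt{\eta_0}\,s^{1-i}\quad\hbox{on }U\cap B(x,2s),
\qquad 0\leq i\leq3.
\eqno(4.4)
$$
These balls cover $U$.

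Let $\Pi(z)$ be the spectral projection of $\frac12(D\pi+D\pi^t)$ for the
eigenvalues below $1/2$. By $(4.4)$ it is smooth, and close to the normal
projection $P^\perp$ of $P$. Put
$$
N(S,d)=\{z\in U:\ \Pi(z)(z-\pi(z))=0\}.
\eqno(4.5)
$$
In $B(x,2s)$ this equation is equivalent to $P^\perp\Pi(z)(z-\pi(z))=0$.
After scaling by $1/s$, that is a $C^2$-small perturbation of
$P^\perp(z-x)=0$. So $N(S,d)$ is locally a single $C^2$-small graph over
$P$, and it stays within $C\sqrt{\eta_0}\,\sigma$ of $S$. This gives
smoothness, properness and (b).

The value $\pi(z)$ depends only on $S\cap B(z,3\sigma(z))$, and $\pi=\pi_P$
for a plane. This gives (a). In (d), the local graphs make $N(S,d)$ a
section of a tubular neighbourhood of $S$.

In (c), the approximating planes of $S$ and $S'$ are within $C\eta_0s$ of
each other near $x$. So both $\pi$ and $\pi'$ satisfy $(4.4)$ on
$B(x,s/10)$ with the same $P$, and so does $(1-t)\pi+t\pi'$. Apply $(4.5)$
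to these maps in the union of the balls $B(x,s/10)$. We obtain a smooth
family of compact submanifolds from $N(S,d)$ to $N(S',d')$, which is
constant where $\pi=\pi'$. The isotopy extension theorem gives (c).

\medskip
A {\it tangle} is a compact $m$-dimensional submanifold of a closed ball
$B$ centred at $0$ which agrees with $\R^m\cap B$ near $\partial B$ and has
no other boundary. Tangles are taken up to isotopy fixed near $\partial B$.
Let $e:B\to\R^n$ be a smooth embedding with $e^{-1}(X)=\R^m\cap B$. To
{\it insert} a tangle $\tau$ in $X$ by $e$ is to form
$(X\setminus e(B))\cup e(\tau)$.

\medskip
{\bf Lemma 4.7} {\it Let $X$ be closed and connected. The types of $X$ and
$\tau$ determine the type of the result of an insertion up to at most four
possibilities. Each of these has a representative with
$\int|h|^m\leq\int_X|h|^m+\int_\tau|h|^m+1$.}

\medskip
{\it Proof.} A path of embeddings $e$ gives an isotopy of the results. Any
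$e$ can be shrunk towards its centre and then deformed to its differential,
in a chart where $X$ is linear. So only the component of $De(0)$ in the
bundle of frames adapted to $X$ matters. This bundle has at most four
components, and each contains an orthonormal frame at any given point.

Near that point write $X$ as a graph over its tangent plane, and cut off
the graph function on a ball of radius $\lambda$. The second derivatives
stay bounded, so $\int|h|^m$ changes by $O(\lambda^m)$. Now $X$ contains a
flat disc, and $e$ may be taken to be a similarity. Since $\int|h|^m$ is
scale invariant, the lemma follows.

\section*{5. Proof of Theorem 1.3}

We normalize $\diam M=1$ and write $\simeq$ for isotopy.

\medskip
{\bf Step 1: small energy.} Suppose $F(M_j)\to0$ and $0\in M_j$. By Lemma
4.3, $\varrho_j>\varepsilon$ everywhere for large $j$. By Lemma 4.2 a
subsequence converges to a round sphere $\Sigma$. Fix a small constant $d$.
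Then $M_j$ and $\Sigma$ are $\delta$-flat at all the constants $2^{-k}d$,
$k\geq0$. For large $j$, Lemma 4.6(c),(d) gives
$$
M_j\simeq N(M_j,d)\simeq N(\Sigma,d)\simeq\Sigma.
$$
Hence there is $\varepsilon_1(n)>0$ such that $F(M)<\varepsilon_1$ implies
that $M$ is isotopic to a round sphere.

\medskip
{\bf Step 2: partial smoothings.} Let $Z$ be given by Lemma 4.5. For
$a=(z,t)$ write $|a-x|=\max\{|z-x|,t\}$, and for nonempty $W\subset Z$ put
$$
d_W(x)=\min_{a\in W}|a-x|.
$$
Call $W$ {\it sufficient} if it contains $(z_0,1)$ and a witness for every
bad pair $(x,r)$ with $r\geq\kappa d_W(x)$. In that case $d_W\leq\diam M$
on $M$. A witness in $W$ forces $d_W(x)<2r$, so
$$
\beta_M(x,r)\leq\delta\qquad\hbox{for }x\in M,\quad
\kappa d_W(x)\leq r\leq d_W(x)/2.
\eqno(5.1)
$$
Thus $X_W=N(M,d_W)$ is defined.

The set $Z$ is sufficient, and for it $(5.1)$ holds for all
$r\leq d_Z(x)/2$. Applying Lemma 4.6(c),(d) to the functions
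$\min\{d_Z,2^{-k}\}$, we get $X_Z\simeq M$.

\medskip
{\bf Step 3: an innermost cluster.} Let $W$ be sufficient, and put
$\Lambda=1000n/\kappa$. Let $c$ be the first component of an element of
$W$, and let $R$ be a power of $2$. Call $(c,R)$ a {\it neck} if
$$
K=\{a\in W:\ |a-c|\leq R\}
$$
is nonempty and no $a\in W$ satisfies $R<|a-c|<\Lambda R$. Each $(c,1)$ is
a neck. Choose a neck with least $R$. If $K=W$, then $R=1$. Otherwise
$\Lambda R\leq1$, so $(z_0,1)\notin K$.

In Steps 4 and 5 we translate and dilate so that $c=0$ and $R=1$, and we
write $B_r=B(0,r)$ and $d=d_W$. Then $|d_K(x)-|x||\leq1$ everywhere, and
$d=d_K$ on $B_{\Lambda/3}$.

\medskip
{\bf Step 4: cutting off the cluster.} Suppose $K\neq W$. Put
$W'=W\setminus K$ and $d'=d_{W'}$, so that $d'(x)\geq\Lambda-|x|$.

A pair $(x,r)$ with a witness in $K$ has $|x|\leq2$ and
$r\leq1<\kappa d'(x)$. Hence $W'$ is sufficient. For the same reason, for
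$x\in M$,
$$
\beta_M(x,r)\leq\delta\quad\hbox{if }\ \kappa d(x)\leq r\leq d'(x)/2\
\hbox{ and either $r>1$ or $|x|>2$}.
\eqno(5.2)
$$
In particular, after a rotation, $D_{0,100}(M,\R^m)\leq\delta$. Define
$$
S_0=(M\setminus B_{30})\cup(\R^m\cap\bar B_{30}),\qquad
S_1=(S_0\setminus B_{10})\cup(M\cap\bar B_{10}).
$$
Both are within Hausdorff distance $200\delta$ of $M$.

The sets $S_1$ and $M$ differ only where $d\geq9$, so they are
$O(\delta)$-close at $d$. By $(5.1)$ with $r=2\kappa d(x)$, the set $S_1$
is $O(\delta)$-flat at $d$. Therefore
$$
X_W\simeq N(S_1,d).
\eqno(5.3)
$$

We claim that $S_0$ is $O(\delta)$-flat at every $1$-Lipschitz function $f$
with $d\leq f\leq d'$. Let $x\in S_0$ and $r=\kappa f(x)$. If $B(x,2r)$
misses $\partial B_{30}$, then in this ball $S_0$ is either a plane or a
part of $M$ to which $(5.2)$ applies. Otherwise $f(x)\geq28$, so the
distance between $S_0$ and $M$ is $O(\delta)r$. Take $x'\in M$ with
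$|x-x'|\leq200\delta$. Then $\kappa d(x')\leq2r\leq d'(x')/2$, and either
$2r>1$ or $|x'|\geq28$. So $\beta_M(x',2r)\leq\delta$ by $(5.2)$, which
proves the claim.

Apply Lemma 4.6(c) to the functions $\min\{d',d+2^{-k}\}$,
$k\in\mathbb Z$. They pass from $d'$ to within a factor $2$ of $d$ in
finitely many steps, each of ratio at most $2$. Since $S_0$ and $M$ are
$O(\delta)$-close at $d'$, we obtain
$$
N(S_0,d)\simeq N(S_0,d')\simeq X_{W'}.
\eqno(5.4)
$$
By Lemma 4.6(a), $N(S_0,d)$ and $N(S_1,d)$ agree outside $B_{15}$, and
$N(S_0,d)$ equals $\R^m$ in $B_{25}$. Thus, up to isotopy, $X_W$ is
obtained from $X_{W'}$ by inserting the tangle
$$
\tau=N(S_1,d)\cap\bar B_{20}.
$$
If $X_W$ is connected, then so is $X_{W'}$, since a component missing the
ball would survive the insertion.

\medskip
{\bf Step 5: the complexity of one piece.} When $K=W$ we put $S_1=M$ and
$\tau=X_W$. We claim that in both cases
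$$
\int_\tau|h|^m\leq C|K|,
\eqno(5.5)
$$
and that the type of $\tau$ belongs to a list of at most $C^{|K|}$ types
which depends only on $m$, $n$ and $|K|$.

Start with $[-32,32]^n$, and subdivide a cube $Q$ dyadically whenever
$\diam Q>\delta\inf_Qd$. We count the subdivided cubes. Let
$A\geq\sqrt n/\delta$ be a fixed power of $2$. There are at most $C$ cubes
whose side $\ell$ satisfies $\Lambda A\ell>1$.

For any other subdivided cube there is $(z,t)\in K$ with $t\leq A\ell$ and
$\dist(z,Q)\leq A\ell$. By the minimality of $R$, the pair $(z,A\ell)$ is
not a neck. So some $a'=(z',t')\in W$ satisfies
$$
A\ell<|a'-z|<\Lambda A\ell\leq1.
$$
Then $|a'-c|\leq2$, whence $a'\in K$. Also $t'>A\ell$ or $|z'-z|>A\ell$.
Fix a unit vector $v$, and apply Lemma 4.4 to the set
$\{z,\,z+tv:\ (z,t)\in K\}$. It shows that there are at most $C|K|$ such
cubes.

The subdivision tree therefore has at most $C|K|$ vertices. Each leaf lies
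in a ball $B(z,\kappa d(z))$, so $(5.5)$ follows from Lemma 4.6(b).

On each leaf $Q$ we have $\diam Q\leq\delta d\leq3\diam Q$. Mark the leaves
which meet $S_1$. There are at most $C^{|K|}$ marked trees. Suppose two
configurations give the same marked tree. Then in $[-32,32]^n$ their
functions $d$ agree within a factor $3$, and their sets $S_1$ are
$\delta$-close at $d$. By Lemma 4.6(c) the two pieces are isotopic. For
tangles we use its local formula in $B_{25}$. The family is stationary near
$\partial B_{20}$, because both sets equal $\R^m$ for $10<|x|<30$. This
proves the claim.

\medskip
{\bf Step 6: conclusion.} Begin with $W=Z$ and repeat Steps 3 and 4. This
partitions $Z$ into nonempty clusters $K_1,\dots,K_l$. It presents $M$, up
to isotopy, as the result of $l-1$ successive insertions into connected
submanifolds, starting from one closed piece.

By $(5.5)$ and Lemma 4.7, $M$ is isotopic to some $X$ with
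$$
\int_X|h|^m\leq C|Z|\leq C(1+F(M)).
\eqno(5.6)
$$
For $|Z|=k$ there are at most $2^k$ choices of $(|K_1|,\dots,|K_l|)$, at
most $C^k$ choices of the pieces, and at most $4^k$ ways to assemble them.
So the submanifolds with $F\leq\Theta$ have at most $e^{C(1+\Theta)}$ types.

By Step 1 only the round sphere occurs when $F<\varepsilon_1$. When
$F\geq\varepsilon_1$ we have $1+F\leq CF$. With $(2.1)$, this proves (i)
and (iii).

By the Chern--Lashof theorem [5], the sum of the Betti numbers of $X$ is at
most its total absolute curvature, which is at most $C\int_X|h|^m$. Thus
(i) implies (ii), and the proof of Theorem 1.3 is complete.

\section*{6. Some Related Results}

The total absolute curvature is the average number of critical points of a
height function [5]. Hence Theorem 1.3(i) also gives the following bound,
which for knots is a bound on the bridge number.

\medskip
{\bf Corollary 6.1} {\it $M$ is isotopic to a submanifold on which some
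height function is a Morse function with at most $2+C\,E(M)$ critical
points.}

\medskip
We now show that linear growth is the right order.

\medskip
{\bf Theorem 6.1} {\it The infimum $e_g$ of $E$ over closed connected
oriented surfaces of genus $g$ in $\R^n$, $n\geq3$, satisfies
$$
4\pi^2g\leq e_g\leq\frac{5\pi^3}{3}\,g.
\eqno(6.1)
$$
For $2\leq m<n$, the connected sum of $k$ copies of $S^1\times S^{m-1}$
embeds in $\R^n$ with $E\leq Ck$.}

\medskip
{\it Proof.} Flatten two submanifolds $M,M'$ near one point each, as in
Lemma 4.7. The integrand of $(1.2)$ stays uniformly bounded, so the
energies change by $O(\lambda^m)$. Invert $M'$ at the centre of its flat
disc. The image has energy $E(M')$ and is a plane outside a ball, so it
defines a tangle.

Insert a similar copy of this tangle, of size $s$, at the centre of the
flat disc of $M$, matching orientations. Pairs of points outside the tangle
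contribute at most $E(M)$. Pairs with one point in the tangle and the other
in the tangle or the flat disc contribute at most $E(M')$. The remaining
pairs contribute $O(s^m)$.

Thus a connected sum can be formed whose energy exceeds $E(M)+E(M')$ by as
little as we please. The theorem follows by induction, using $(1.4)$ and
the stereographic image of Example 1.

\medskip
We have not determined the best constant in $(1.4)$.

\medskip
{\bf Problem.} Is $e_1=5\pi^3/3$? What is the value of
$\lim_{g\to\infty}e_g/g$?

\end{document}
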